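# Low energy spectrum of the open XXZ chain in a magnetic field, for every anisotropy Δ > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** The low-lying spectrum of the spin-½ XXZ chain with free ends in a uniform magnetic field is determined for every anisotropy $\Delta>1$, with no smallness assumption on the perpendicular coupling. In the antiferromagnetic case, exactly two levels of a long chain are shown to lie below a gap that is uniform in the length $N$, for all fields below a critical value. The gap, and with it the critical field, is computed up to an error of order $N^{-2}$. For even $N$ the two levels differ by $\gamma k^{N/2}(1+\mathcal O(N^{-1}))$, with explicit $\gamma>0$ and $k<1$. The proof rests on an operator-norm estimate for the fusion relation of the transfer matrices. This estimate controls all eigenvalues at once, so that neither completeness of the Bethe ansatz nor the string hypothesis is needed.

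## 1 Introduction

This paper concerns the open XXZ chain with parallel coupling $J$, perpendicular coupling $t$ and magnetic field $h$. Del Vecchio, Fröhlich, Pizzo and Ranallo [DFPR] proved that the gap of the Ising chain survives, uniformly in the length, when $|t|$ is below a small unspecified threshold. For the antiferromagnet they assume $h<|J|/2$, locate the gap up to $\mathcal O(|t|)$, and bound the splitting of the two Néel levels of an even chain by $\mathcal O(|t|)$. We treat the whole range $|t|<2|J|$ and find the exact asymptotics of both the gap and the splitting.

Our analysis is based on Sklyanin's commuting transfer matrices [Sk]. The product of two of them, at suitably shifted arguments, is a scalar plus a remainder. We prove that the remainder is exponentially small in *operator norm*, for every $\Delta>1$. It follows that every energy level is, up to a constant and an exponentially small error, a sum of one-particle energies. The number of particles is a conserved quantity whose multiplicities can be read off in the Ising limit.

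The value of the antiferromagnetic gap has long been predicted by the Bethe ansatz [dCG]. For open chains, the Bethe equations were studied by Kapustin and Skorik [KS] and by Grijalva, De Nardis and Terras [GDT]. The latter find a gap and an exponentially small splitting; see also Fendley's strong zero mode [F]. Such analyses compare particular families of solutions and do not exclude other low-lying eigenvalues. On rings, particular families have been controlled rigorously [Ko, DGHMT], but even the identification of the second eigenvector of the transfer matrix is described as unproved in [BF]. Aizenman, Duminil-Copin and Warzel [ADW] proved Néel order for all $\Delta>1$, and a gap in infinite volume for related chains of higher spin. To our knowledge, a uniform gap for the finite antiferromagnetic chain with free ends was proved only for large $\Delta$, and the prefactor of the splitting was not known. The ferromagnetic chain is much better understood [KN, NS]. Our result for it is elementary and is included to cover both parts of the theorem in [DFPR].

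Several ingredients are borrowed. Dropping the remainder gives the inversion relation of Stroganov and Baxter [St, B], from which Klümper and Zittartz [KZ] computed excitation energies in terms of zeros of eigenvalues. Fusion for open chains is due to Mezincescu and Nepomechie [MN]. For the isotropic chain, smallness of the remainder has been studied on the ground state [Q] and in Hilbert–Schmidt norm [IMP]. What we add is the bound on all states, the resulting control of all zeros, and the counting of states.

### 1.1 Definition of the model

On $(\mathbb C^2)^{\otimes N}$ we consider
$$K_N=-J\sum_{i=1}^{N-1}\sigma^z_i\sigma^z_{i+1}+\frac t2\sum_{i=1}^{N-1}(\sigma^x_i\sigma^x_{i+1}+\sigma^y_i\sigma^y_{i+1})-hM,\qquad M=\sum_{i=1}^N\sigma_i^z ,$$
with $h\ge0$ and $0<|t|<2|J|$. We set
$$\Delta=\frac{2|J|}{|t|}=\cosh\eta\quad(\eta>0),\qquad q=e^{-\eta},\qquad \Omega=|t|\sinh\eta=\sqrt{4J^2-t^2}.$$
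The results involve the constants
$$\mu=\Omega\prod_{l\ge1}\tanh^2\frac{l\eta}2,\qquad k=4q\prod_{l\ge1}\Big(\frac{1+q^{4l}}{1+q^{4l-2}}\Big)^4,\qquad \gamma=\Omega\,\varkappa\, e^{-\Sigma},$$
where
$$\varkappa=\prod_{l\ge1}\tanh^4 l\eta,\qquad \Sigma=\sum_{l=1,3,\dots}\frac{q^l}{l\cosh l\eta}+\sum_{l=2,4,\dots}\frac1{l\cosh l\eta}.$$
The number $k\in(0,1)$ is the elliptic modulus of nome $q^2$. For small $t$ one has $\mu=2|J|-2|t|+\mathcal O(t^2/|J|)$.

### 1.2 Statement of the main result and organization of the paper

**Theorem.** *Let $0<|t|<2|J|$.*

**(a)** *Let $J>0$, $h>0$ and $N\ge2$. The ground state of $K_N$ is non-degenerate, and the gap above it equals $\min\{2hN,\ 2h+2Je_N\}$, where*
$$\frac{1-\Delta^{-2}}{1+\Delta^{1-N}}\le e_N\le1-\Delta^{-2}.$$

**(b)** *Let $J<0$. For each $\Delta_0>1$ there are $N_0$ and $C$, depending only on $\Delta_0$, such that the following holds for $\Delta\ge\Delta_0$, $N\ge N_0$ and $0\le h\le\mu-C|t|N^{-2}$. The operator $K_N$ has a two-dimensional invariant subspace $\mathcal G$, independent of $h$, for which the eigenvalues $E\le E'$ on $\mathcal G$ and the lowest eigenvalue $E''$ on $\mathcal G^\perp$ satisfy:*

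- *if $N$ is odd,*
$$E'-E=2h,\qquad \big|E''-E-\min\{\mu,\,2\mu-2h\}\big|\le C|t|N^{-2};$$
- *if $N$ is even,*
$$\Big|\frac{E'-E}{\gamma\,k^{N/2}}-1\Big|\le\frac CN,\qquad \big|E''-E-(\mu-2h)\big|\le C|t|N^{-2}.$$

**Remark 1.1.** The critical field depends on the parity of $N$. For even $N$, the gap above the Néel doublet closes at $h=\mu/2$ in the limit $N\to\infty$. For odd $N$ and $0<h<\mu$, the ground state of a long chain is unique and its gap tends to $\min\{2h,2\mu-2h\}$.

**Remark 1.2.** The constants are uniform as $t\to0$. Hence the theorem contains the main theorem of [DFPR], the finitely many lengths $N<N_0$ being covered by ordinary perturbation theory. Our proof uses integrability, so it does not apply to the more general perturbations that the method of [DFPR] also handles.

**Remark 1.3.** As a check on $\gamma$, direct diagonalization for $N=4$ gives $E'-E=4|t|\Delta^{-1}(1-\frac{19}4\Delta^{-2}+\dots)$. Both terms agree with the expansion of $\gamma k^2$.

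**Summary of contents.** Sect. 2 introduces the tools and outlines the argument. Sect. 3 contains the operator-norm estimate. In Sect. 4 we describe the entire spectrum. In Sect. 5 we construct the lowest eigenvectors and prove the theorem.

**Notation.**

1) We write $\Delta_0=\cosh\eta_0$ and $r=\eta_0/8$. Positive constants $c,C$, and those implied by $\mathcal O(\cdot)$, depend only on $\eta_0$. We assume $\eta\ge\eta_0$ and $N\ge N_0$, and we increase $N_0$ finitely many times.

2) Zeros of $i\pi$-periodic functions are counted modulo $i\pi$, with multiplicity.

3) The letter $M$ also denotes an eigenvalue of the operator $M$.

## 2 Proof strategy

Conjugation by $\prod_{i\text{ odd}}\sigma^z_i$ changes the sign of $t$. Except in Sect. 5.3 we take $t>0$ and $J<0$, so that
$$K_N=\tfrac t2H-hM,\qquad H=\sum_{i=1}^{N-1}\big(\sigma^x_i\sigma^x_{i+1}+\sigma^y_i\sigma^y_{i+1}+\Delta\,\sigma^z_i\sigma^z_{i+1}\big).$$

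### 2.1 Transfer matrices

Let
$$R(u)=\begin{pmatrix}\sinh(u+\eta)&0&0&0\\0&\sinh u&\sinh\eta&0\\0&\sinh\eta&\sinh u&0\\0&0&0&\sinh(u+\eta)\end{pmatrix}.$$
It satisfies the Yang–Baxter equation $R_{12}(u)R_{13}(u+u')R_{23}(u')=R_{23}(u')R_{13}(u+u')R_{12}(u)$. With an auxiliary spin $a$, define
$$X_a(u)=R_{aN}(u)\cdots R_{a1}(u),\qquad \hat X_a(u)=R_{a1}(u)\cdots R_{aN}(u),\qquad T(u+\tfrac\eta2)=\operatorname{tr}_aX_a(u)\hat X_a(u).$$
Up to a scalar factor, $T$ is Sklyanin's transfer matrix for free ends ($\xi_\pm=i\pi/2$ in [Ki, Sect. 2]). The operators $T(v)$ commute with each other [Sk], with $M$, and with the spin flip $\prod_i\sigma_i^x$. Moreover,
$$T(-v)=T(v)=T(v+i\pi),\qquad T(v)^*=T(\bar v),\tag{2.1}$$
$$T(\tfrac\eta2)=2\sinh^{2N}\eta,\qquad T'(\tfrac\eta2)=2\sinh^{2N-1}\eta\,(H+N\Delta).\tag{2.2}$$

These facts are standard. Evenness can be seen as follows. By crossing symmetry [Ki, (2.13)], $T(v)$ is $2(-1)^N$ times the expectation of $X_a(v-\frac\eta2)X_b(-v-\frac\eta2)$ in the singlet of two auxiliary spins $a,b$. The singlet is an eigenvector of the symmetric matrix $R_{ab}(2v)$, so the Yang–Baxter equation allows the two factors to be exchanged.

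By (2.1), the $T(v)$ are normal. Hence there is an orthonormal basis of *joint eigenvectors* of $M$ and all $T(v)$. They are eigenvectors of $K_N$, by (2.2). We denote the eigenvalue of $T(v)$ on a joint eigenvector by $\tau(v)$. It is entire, even, $i\pi$-periodic, and real on the real axis.

### 2.2 Two elliptic functions

We use classical properties of the Jacobi functions [WW, Chs. 21–22]. Below, $\mathsf K$ is the quarter period belonging to the nome in question.

For the nome $q^2$, let $B(u)=k\operatorname{sn}^2(2i\mathsf Ku/\pi)$. In the strip $|\operatorname{Re}u|\le\eta/2$ this function is holomorphic and $i\pi$-periodic, and its only zero is a double zero at $0$. It has modulus $1$ on the boundary and modulus at most $k$ on the imaginary axis. The three-lines theorem gives
$$|B(u)|\le k^{1-2|\operatorname{Re}u|/\eta}.\tag{2.3}$$
Note that $cq\le k\le\min\{4q,1-c\}$, so that $c\eta\le\log(1/k)\le C\eta$.

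For the nome $q$, let
$$\omega(v)=\frac{2\mathsf K}\pi\operatorname{dn}\frac{2i\mathsf Kv}\pi=\sum_{l\in\mathbb Z}\frac{e^{2lv}}{\cosh l\eta},$$
where the series converges for $|\operatorname{Re}v|<\eta/2$. This function is even, and $\omega(v+i\pi)=\omega(v)=-\omega(v+\eta)$. Up to these shifts its only pole is a simple pole at $\eta/2$, with residue $-1$. On the imaginary axis it is positive, with minimum $\omega(i\pi/2)=\mu/\Omega$. Since $\Omega q\le t$, the series gives, for real $x$ and real $|\xi|\le r$,
$$\Omega\operatorname{Re}\omega(\xi+ix)\ge\mu-Ct\xi^2,\qquad \Omega\,\omega(ix)=\mu+\mathcal O\big(t(x-\tfrac\pi2)^2\big).\tag{2.4}$$

The series and antiperiodicity also show that $\omega$ and $\omega'$ are $\mathcal O(1)$ on the lines $\operatorname{Re}v=\frac\eta2\pm r$. By the maximum principle, $\omega(v)-\coth(\frac\eta2-v)=\mathcal O(1)$ between these lines. At $v_*=(\eta+i\pi)/2$ one has $\omega=0$ and $\omega'=-\varkappa$. Therefore
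$$\omega(v_*+\delta)=-\varkappa\delta+\mathcal O(\delta^2)\qquad(|\delta|\le c).\tag{2.5}$$

### 2.3 Outline of the argument

By (2.2), the energy is a logarithmic derivative of $\tau$ at $\eta/2$. We show that $\tau(u+\frac\eta2)\tau(u-\frac\eta2)$ is almost independent of the eigenvector for $|\operatorname{Re}u|<\eta/2$. This has three consequences.

I) Apart from one pair near $\pm v_*$, the relevant zeros of $\tau$ lie close to the imaginary axis.

II) Each pair of zeros near that axis contributes at least $\mu-\mathcal O(tN^{-2})$ to the energy.

III) The number of such pairs cannot change as $\eta\to\infty$, where it becomes the number of domain walls.

These statements give the gap and an exponential upper bound on the splitting. Bethe vectors enter only afterwards, to show that the bounds are attained.

## 3 The fusion relation

### 3.1 Fusion formulae

Let $\mathbb C^3$ have the orthonormal basis $e_+,e_0,e_-$, and set $\Gamma(u)=\operatorname{diag}(\cosh u,\cosh(u-\eta),\cosh u)$. Define $\ell(u)$ on $\mathbb C^3\otimes\mathbb C^2$ as follows. It multiplies $e_+\otimes{\uparrow}$ and $e_-\otimes{\downarrow}$ by $\sinh(u+\eta)$. On each of the pairs $(e_+\otimes{\downarrow},\,e_0\otimes{\uparrow})$ and $(e_-\otimes{\uparrow},\,e_0\otimes{\downarrow})$ it acts by
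$$\begin{pmatrix}\sinh(u-\eta)&\beta\\ \beta&\sinh u\end{pmatrix},\qquad\beta=\sqrt{\sinh\eta\,\sinh2\eta}.\tag{3.1}$$
We write $\ell_j$ for $\ell(u)$ acting on $\mathbb C^3$ and the site $j$. With $d(u)=\sinh(u+\eta)\sinh(u-\eta)$, set
$$\phi(u)=\frac{4\,d(u)^{2N+1}}{\sinh(2u+\eta)\sinh(2u-\eta)},$$
$$W(u)=\frac{\sinh^{2N}u}{d(u)^{2N+1}}\operatorname{tr}_{\mathbb C^3}\big[\Gamma(-u)\,\ell_N\cdots\ell_1\,\Gamma(u)\,\ell_1\cdots\ell_N\big].\tag{3.2}$$
The next identity is a case of the fusion relation of [MN]. We derive it because the precise form of $W$ matters.

**Proposition 3.1.** *One has*
$$T(u+\tfrac\eta2)\,T(u-\tfrac\eta2)=\phi(u)\big[\cosh^2u+\sinh^2u\;W(u)\big].\tag{3.3}$$

*Proof.* A direct computation with partial transposes gives $R^{t_a}_{ab}(-w-2\eta)R^{t_a}_{ab}(w)=-\sinh w\sinh(w+2\eta)$. Hence, for matrices $U_a,V_b$ with operator entries,
$$\operatorname{tr}_{ab}\big[R_{ab}(-w-2\eta)\,U_a\,R_{ab}(w)\,V_b\big]=-\sinh w\sinh(w+2\eta)\operatorname{tr}_aU_a\operatorname{tr}_bV_b .$$
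Take $w=2u-\eta$, $U_a=X_a(u)\hat X_a(u)$ and $V_b=X_b(u-\eta)\hat X_b(u-\eta)$. The Yang–Baxter equation gives $\hat X_a(u)R_{ab}(w)X_b(u-\eta)=X_b(u-\eta)R_{ab}(w)\hat X_a(u)$. With $L_j=R_{aj}(u)R_{bj}(u-\eta)$, we obtain
$$-\sinh(2u+\eta)\sinh(2u-\eta)\,T(u+\tfrac\eta2)T(u-\tfrac\eta2)=\operatorname{tr}_{ab}\big[R_{ab}(-2u-\eta)\,L_N\cdots L_1\,R_{ab}(2u-\eta)\,L_1\cdots L_N\big].$$

In the space of $a,b$ use the basis
$$s={\uparrow\downarrow}-{\downarrow\uparrow},\qquad e_+={\uparrow\uparrow},\qquad e_0=\sqrt{\Delta/2}\,({\uparrow\downarrow}+{\downarrow\uparrow}),\qquad e_-={\downarrow\downarrow}.$$
Multiplying out the two $R$-matrices shows that $L_j(s\otimes\psi)=d(u)\,s\otimes\psi$ for all $\psi$. Thus $L_j$ is block triangular. Its diagonal block on the span of $e_+,e_0,e_-$ is $\sinh u\;\ell_j$. The matrix $R_{ab}(2u-\eta)$ is diagonal. It equals $2\cosh u\sinh(u-\eta)$ on $s$ and $2\sinh u\;\Gamma(u)$ on the other three vectors.

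The trace is the sum of the traces of the two diagonal blocks. These are $-4\cosh^2u\;d^{2N+1}$ and $-4\sinh^2u\;d^{2N+1}W$. ∎

### 3.2 Operator norm of the remainder

**Theorem 3.2.** *For all $\eta>0$, $N\ge1$ and $|\operatorname{Re}u|\le\eta/2$,*
$$\|W(u)\|\le3\coth^2(\eta/2)\;k^{N(1-2|\operatorname{Re}u|/\eta)}.\tag{3.4}$$

*Proof.* First let $\operatorname{Re}u=\eta/2$. Then
$$\sinh(u-\eta)=-\overline{\sinh u},\qquad|\sinh u|^2+\beta^2=|\sinh(u+\eta)|^2 .$$
By (3.1), $\ell(u)$ is therefore $|\sinh(u+\eta)|$ times a unitary matrix. On the same line,
$$|d(u)|=|\sinh u\,\sinh(u+\eta)|,\qquad\|\Gamma(u)\|=|\cosh u|,\qquad\|\Gamma(-u)\|=|\cosh(u+\eta)|.$$
The partial trace increases the norm by at most a factor $3$. All powers with exponent $2N$ in (3.2) cancel, and
$$\|W(u)\|\le3\,|\coth u\,\coth(u+\eta)|\le3\coth^2(\eta/2).$$

By (2.1) and (3.3), $W$ is even and $i\pi$-periodic. So the same bound holds for $\operatorname{Re}u=-\eta/2$. By (3.2), $W$ is holomorphic in the closed strip and vanishes to order at least $2N$ at $0$. Thus $W/B^N$ is holomorphic and periodic there, and $|B|=1$ on the boundary. The maximum principle, applied to matrix elements, gives $\|W\|\le3\coth^2(\eta/2)|B|^N$. Now use (2.3). ∎

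## 4 Zeros of the eigenvalues and control of the spectrum

### 4.1 Location of the zeros

**Lemma 4.1.** *There is a constant $A$ such that every eigenvalue $\tau$ has exactly one zero in the strip $A/N\le\operatorname{Re}v\le\eta-A/N$. This zero is $v_*+\delta$, with $\delta$ real and $|\delta|\le Ck^{N/2}$.*

*Proof.* By (3.3), a joint eigenvector is an eigenvector of $W(u)$. Call the eigenvalue $W_\tau(u)$. Then
$$\tau(\tfrac\eta2+u)\,\tau(\tfrac\eta2-u)=\phi(u)\cosh^2u\,\big[1+\tanh^2u\;W_\tau(u)\big],\tag{4.1}$$
and $\phi$ has no zeros or poles for $|\operatorname{Re}u|<\eta/2$. For $r\le|\operatorname{Re}u|\le\eta/2-A/N$, Theorem 3.2 gives $|\tanh^2u\;W_\tau(u)|\le Ck^{2A/\eta}\le Ce^{-cA}$. Fix $A$ so that this is at most $1/2$, and take $N_0>A/r$.

By Rouché's theorem on the cylinder $\mathbb C/i\pi\mathbb Z$, the function (4.1) has as many zeros in $|\operatorname{Re}u|\le\eta/2-A/N$ as $\cosh^2u$, namely two. Both satisfy $|\operatorname{Re}u|<r$. The two factors on the left are exchanged by $u\mapsto-u$, so the first has exactly one zero $u_0$.

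Since $\bar u_0$ is also a zero, $\operatorname{Im}u_0$ is $0$ or $\pi/2$ modulo $\pi$. We have $u_0\ne0$ by (2.2), and $|\coth u_0|^2=|W_\tau(u_0)|\le Ck^{3N/4}<1$. Hence $u_0=i\pi/2+\delta$ with $\delta$ real and $|\delta|\le Ck^{3N/8}$. In particular $k^{-2N|\delta|/\eta}\le C$. A second use of (3.4) gives $\tanh^2\delta\le Ck^N$. ∎

The function $\tau$ is even about both $0$ and $i\pi/2$. Its zeros in $|\operatorname{Re}v|<A/N$ can therefore be listed as $\pm v_1,\dots,\pm v_n$. We call $n$ the *spinon number* of the eigenvector.

### 4.2 The energy of an arbitrary eigenvector

**Proposition 4.2.** *There is a real number $\mathcal E_N$, depending only on $J,t,N$, such that the eigenvalue of $K_N$ on every joint eigenvector equals*
$$\mathcal E_N-hM+\Omega\Big[\sum_{j=1}^n\operatorname{Re}\omega(v_j)-\frac{\varkappa\delta}2+\mathcal O(k^{3N/4})\Big].\tag{4.2}$$

*Proof.* Integrate $\omega\tau'/\tau$ around the part $-\frac\eta2+r<\operatorname{Re}v<\frac\eta2+r$ of the cylinder. The zeros of $\tau$ in this region are $\pm v_j$ and $v_*+\delta$. The only pole of $\omega$ in it is $\eta/2$. Since $\omega(u-\frac\eta2)=-\omega(u+\frac\eta2)$, the two boundary integrals combine, and
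$$2\sum_{j=1}^n\omega(v_j)+\omega(v_*+\delta)-\frac{\tau'}{\tau}(\tfrac\eta2)=\frac1{2\pi i}\int_r^{r+i\pi}\omega(u+\tfrac\eta2)\;\mathrm d\log\big[\tau(u+\tfrac\eta2)\tau(u-\tfrac\eta2)\big].$$

Insert (4.1) on the right. The contribution of $\phi(u)\cosh^2u$ does not depend on the eigenvector. After an integration by parts, the other contribution is
$$-\frac1{2\pi i}\int_r^{r+i\pi}\omega'(u+\tfrac\eta2)\log\big[1+\tanh^2u\;W_\tau(u)\big]\,\mathrm du .$$
It is $\mathcal O(k^{3N/4})$ by (3.4), because $r\le\eta/8$.

By (2.2), the eigenvalue of $K_N$ is $\frac\Omega2\frac{\tau'}\tau(\frac\eta2)-\frac t2N\Delta-hM$. Taking real parts and using (2.5) gives (4.2). ∎

### 4.3 Counting the eigenvectors

Let $\Pi_{ij}=\frac12(1+\sigma^z_i\sigma^z_j)$. The operator $\mathcal D=\sum_{i=1}^{N-1}\Pi_{i,i+1}$ counts the antiferromagnetic domain walls.

**Proposition 4.3.** *The spinon number is the eigenvalue of a self-adjoint operator $\mathcal N$ that commutes with $H$, $M$ and the spin flip. The pairs $(\mathcal N,M)$ and $(\mathcal D,M)$ have the same joint eigenvalues, with the same multiplicities. In particular:*

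1. *$\ker\mathcal N$ is two-dimensional. On it, $M=0$ if $N$ is even, and $M$ has the eigenvalues $\pm1$ if $N$ is odd.*
2. *Every joint eigenvector satisfies $|M|\le n+1$.*

*Proof.* By Lemma 4.1, $T(\frac\eta2+u)$ is invertible for $\operatorname{Re}u=-r$. Define
$$\mathcal N=\frac1{2\pi i}\int_{-r}^{-r+i\pi}T'(\tfrac\eta2+u)\,T(\tfrac\eta2+u)^{-1}\,\mathrm du .$$
As $\tau'/\tau$ is odd, the eigenvalue of $\mathcal N$ is half the number of zeros of $\tau$ in $|\operatorname{Re}v|<\frac\eta2-r$. This is $n$.

Now fix $N\ge N_0$ and let $\eta$ range over $[\eta_0,\infty)$. This is allowed because $N_0$ and $r$ depend only on $\eta_0$. The operator $\mathcal N$ is continuous in $\eta$ and has integer eigenvalues. Its multiplicities in each eigenspace of $M$ are therefore constant.

As $\eta\to\infty$, $R_{aj}(u)/\sinh\eta$ tends to $P_{aj}e^{u\Pi_{aj}}$, where $P_{aj}$ exchanges the two spins. Hence, locally uniformly in $u$,
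$$\frac{T(\frac\eta2+u)}{\sinh^{2N}\eta}\longrightarrow\operatorname{tr}_a\,e^{2u(\mathcal D+\Pi_{aN})}=(1+e^{2u})\,e^{2u\mathcal D}.$$
The limit is invertible on $\operatorname{Re}u=-r$, and $1+e^{2u}$ has winding number zero there. Thus $\mathcal N\to\mathcal D$, which proves the claim on multiplicities.

Statement 1 holds because $\ker\mathcal D$ is spanned by the two Néel configurations. Statement 2 follows from $M=\frac12\sum_{i=1}^{N-1}(\sigma_i^z+\sigma^z_{i+1})+\frac12(\sigma^z_1+\sigma^z_N)$. ∎

## 5 The lowest levels and the main theorem

### 5.1 Eigenvectors at the thresholds

We use the following result of the algebraic Bethe ansatz. It combines Sklyanin's construction of eigenvectors ([Sk]; [Ki, (2.25)–(2.31)]) with the Gaudin formula for their norm [Ki, Sect. 4.3], which shows that they do not vanish. Given $w_1,\dots,w_p\in\mathbb C$ with $p\le N/2$, set
$$Q(v)=\prod_{j=1}^p\sinh(v-w_j)\sinh(v+w_j),\qquad F(v)=\sinh^{2N+1}(v+\tfrac\eta2)\cosh(v-\tfrac\eta2)\,Q(v-\eta).$$

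**Proposition 5.1** ([Sk, Ki]). *Assume that:*

- *none of the numbers $2w_j$, $2w_j\pm\eta$, $w_j\pm w_l$, $w_j\pm w_l\pm\eta$ $(j\ne l)$ lies in $i\pi\mathbb Z$;*
- *$F(w_j)=F(-w_j)$ for all $j$;*
- *the map $(w_l)_l\mapsto\big(\log[F(w_j)/F(-w_j)]\big)_j$ has an invertible Jacobian matrix at this point.*

*Then there is a joint eigenvector with $M=N-2p$ and*
$$\tau(v)=2\,\frac{F(v)-F(-v)}{\sinh(2v)\,Q(v)}.\tag{5.1}$$

Let $m=\lfloor N/2\rfloor-1$ and $b\in\{0,1\}$. We look for $m$ roots $i\lambda_1,\dots,i\lambda_m$ with real $\lambda_j$. If $b=1$ we add a root $w_0=v_*+\epsilon$ with real $|\epsilon|\le1/N$. This is the boundary root of [KS, GDT]. The fixed-point argument below is in the spirit of [Ko, DGHMT].

For $a>0$, the arguments of $\sinh(a+ix)$ and $\cosh(a+ix)$ are
$$\vartheta_a(x)=x+\sum_{l\ge1}\frac{e^{-2al}}l\sin2lx,\qquad\chi_a(x)=x+\sum_{l\ge1}\frac{(-1)^le^{-2al}}l\sin2lx .$$
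Note that $\vartheta_a'\ge\tanh a$. Put $\Theta(x,y)=\vartheta_\eta(x-y)+\vartheta_\eta(x+y)$. Then $F(ix)/F(-ix)=e^{2iZ(x)}$, where
$$Z(x)=(2N+1)\vartheta_{\eta/2}(x)-\chi_{\eta/2}(x)-b\big[\chi_{\eta/2-\epsilon}(x)+\chi_{3\eta/2+\epsilon}(x)\big]-\sum_{j=1}^m\Theta(x,\lambda_j).\tag{5.2}$$
The function $Z$ is odd, and $Z(\pi/2)=\pi(N-m-b)$. For $b=1$, substitution gives $F(w_0)/F(-w_0)=\Phi^{-2}\sinh^2\epsilon$, where
$$\Phi=\sinh(\eta+\epsilon)\,\frac{\cosh^N\epsilon}{\cosh^N(\eta+\epsilon)}\prod_{j=1}^m\left|\frac{\cosh(\frac{3\eta}2+\epsilon+i\lambda_j)}{\cosh(\frac\eta2-\epsilon+i\lambda_j)}\right|.$$
The equations $F(w_j)=F(-w_j)$ therefore hold if
$$Z(\lambda_j)=\pi j\quad(1\le j\le m)\qquad\text{and, for }b=1,\qquad\sinh\epsilon=\pm\Phi.\tag{5.3}$$

**Lemma 5.2.** *The system (5.3) has a solution for $b=0$, and for $b=1$ with either sign. In the latter case $0<|\epsilon|\le Ck^{N/2}$. The solution defines a joint eigenvector with*
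$$n=N-2m-1-b,\qquad M=n+1-b,$$
*whose energy is $\mathcal E_N+n\mu-hM+\mathcal O(tN^{-2})$.*

*Proof.*

*Existence.* Let $z(x)=\int_0^x\omega(iy)\,\mathrm dy$. Then $c\le z'\le C$, $z(\pi/2)=\pi/2$ and $z(\pi)=\pi$. Comparing Fourier coefficients of the derivatives shows that
$$\frac1\pi\int_0^{\pi/2}\Theta(x,y)z'(y)\,\mathrm dy=2\vartheta_{\eta/2}(x)-z(x).\tag{5.4}$$

Parametrize the roots by $Nz(\lambda_j)=\pi j+s_j$ with $|s_j|\le S$, where $1\le S\le\sqrt N$. For $f\in C^2[-\pi,\pi]$, expand $f\circ z^{-1}$ to first order at the points $\pi j/N$ and compare the two resulting Riemann sums with integrals. This gives
$$\Big|\sum_jf(\lambda_j)-\frac N\pi\int_0^{\pi/2}fz'\Big|\le\frac S\pi\int_0^{\pi/2}|f'|+C\|f\|_{C^2},\tag{5.5}$$
with $C$ independent of $S$.

For $f=\Theta(x,\cdot)$ we have $|f'(y)|\le\vartheta'_\eta(x+y)+\vartheta'_\eta(x-y)-2\tanh\eta$. Hence $\frac1\pi\int_0^{\pi/2}|f'|\le1-\tanh\eta$. By (5.2), (5.4) and (5.5),
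$$|Z(x)-Nz(x)|\le(1-\tanh\eta_0)S+C_0\qquad(|x|\le\pi),$$
with $C_0\ge1$ independent of $S$. We fix $S=C_0\coth\eta_0$, so that the right side equals $S$.

To estimate $\Phi$, write
$$\log\left|\frac{\cosh(\frac{3\eta}2+ix)}{\cosh(\frac\eta2+ix)}\right|=\eta+g(x),\qquad g(x)=\sum_{l\ge1}g_l\cos2lx,\qquad g_l=\frac{(-1)^l}l(q^l-q^{3l}).$$
Then
$$\log\Phi=\log\sinh\eta-N\log\cosh\eta+m\eta+\sum_jg(\lambda_j)+\mathcal O(N|\epsilon|).\tag{5.6}$$
Expanding the logarithm of the product that defines $k$, we find
$$\frac1\pi\int_0^{\pi/2}gz'=\sum_{l\ge1}\frac{g_l\,q^l}{1+q^{2l}}=\frac12\log k+\log\cosh\eta-\frac\eta2 .\tag{5.7}$$
Since $m+1\le N/2$, formulae (5.5)–(5.7) give $0<\Phi\le Ck^{N/2}\le1/N$.

The continuous map $s_j\mapsto Nz(\lambda_j)-Z(\lambda_j)$, $\epsilon\mapsto\pm\operatorname{arsinh}\Phi$ thus sends the box $\{|s_j|\le S,\ |\epsilon|\le1/N\}$ into itself. (For $b=0$ the variable $\epsilon$ is omitted.) By Brouwer's theorem it has a fixed point, which solves (5.3).

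*The hypotheses of Proposition 5.1.* Applying (5.5) to $f=\partial_x\Theta(x,\cdot)$ gives $Z'=Nz'+\mathcal O(1)$ for complex $x$ with $|\operatorname{Im}x|\le r$. Consequently
$$\operatorname{Re}Z'(x)\ge cN,\qquad|Z''(x)|\le CN\qquad(|\operatorname{Im}x|\le A/N).\tag{5.8}$$
In particular $0<\lambda_1<\dots<\lambda_m<\pi/2$. Together with $\epsilon\neq0$, this gives the first hypothesis.

The Jacobian matrix of $(\lambda_l)_l\mapsto(Z(\lambda_j))_j$ has the entries
$$Z'(\lambda_j)\,\delta_{jl}+4\sum_{\nu\ge1}q^{2\nu}\sin(2\nu\lambda_j)\sin(2\nu\lambda_l).$$
The second term is a positive semidefinite matrix, so the Jacobian is bounded below by $cN$. For $b=1$ it is bordered by a row and a column with entries $\mathcal O(1)$, and by the corner entry $2\coth\epsilon+\mathcal O(N)$. The Schur complement is $2\coth\epsilon+\mathcal O(N)$, which is nonzero because $|\epsilon|\le Ck^{N/2}$. So Proposition 5.1 applies.

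*The zeros.* For $|\operatorname{Re}v|<A/N$ we have $F(\pm v)\ne0$. There the numerator of (5.1) vanishes at $v=ix$ exactly when $Z(x)\in\pi\mathbb Z$. By (5.8), such $x$ are real and the zeros are simple.

There are $N-m-b+1$ of them in $[0,\pi/2]$. The two endpoints are cancelled by $\sinh2v$, and the points $\lambda_j$ are cancelled by $Q$. This leaves $n=N-2m-1-b\le2$ zeros. They lie in $(\lambda_m,\pi/2)$, an interval of length $\mathcal O(1/N)$ by (5.8). The energy now follows from (4.2) and (2.4), since
$$\Omega k^{N/2}\le Ct\,k^{N/2-1}\le CtN^{-2}.\tag{5.9}$$
∎

### 5.2 Splitting of the two Néel levels

**Lemma 5.3.** *For even $N$, the two eigenvalues of $K_N$ on $\ker\mathcal N$ differ by $\gamma k^{N/2}(1+\mathcal O(N^{-1}))$.*

*Proof.* Take $b=1$ in Lemma 5.2, so that $n=M=0$. We first relate $\delta$ to $\epsilon$. For real $|y|\le r$, the definition of $F$ gives
$$\frac{F(v_*+y)}{F(-v_*-y)}=\sinh y\,\sinh(y+\epsilon)\,G(y),\qquad G>0,\quad|(\log G)'|\le CN .$$
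This expression equals $1$ at $y=\epsilon$. For $|y|\le3|\epsilon|$ it therefore equals $\frac{y(y+\epsilon)}{2\epsilon^2}(1+\mathcal O(N|\epsilon|))$. By continuity it also takes the value $1$ at some $y=-2\epsilon+\mathcal O(N\epsilon^2)$. The denominator of (5.1) does not vanish there, so this point is $\delta$, by Lemma 4.1. By (4.2), the energy is
$$\mathcal E_N+\Omega\big[\varkappa\epsilon+\mathcal O(k^{3N/4})\big].\tag{5.10}$$
The two signs in (5.3) give opposite signs of $\delta$. The two eigenvectors are thus linearly independent, and they span $\ker\mathcal N$.

It remains to compute $\Phi$. The points $0,\lambda_1,\dots,\lambda_m,\pi/2$ are $Z^{-1}(\pi j)$ for $0\le j\le m+1$. By (5.8), $(f\circ Z^{-1})''=\mathcal O(N^{-2}\|f\|_{C^2})$. The trapezoidal rule gives
$$\sum_jf(\lambda_j)=\frac1\pi\int_0^{\pi/2}fZ'-\frac{f(0)+f(\pi/2)}2+\mathcal O(N^{-1}\|f\|_{C^2}).\tag{5.11}$$
Insert this, with $f=\partial_x\Theta(x,\cdot)$, in the derivative of (5.2). We get
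$$Z'(x)+\frac1\pi\int_{-\pi/2}^{\pi/2}\vartheta_\eta'(x-y)Z'(y)\,\mathrm dy=\big[(2N+1)\vartheta'_{\eta/2}+\vartheta'_\eta+\chi'_\eta-2\chi'_{\eta/2}-\chi'_{3\eta/2}\big](x)+\mathcal O(N^{-1}).$$
Let $Z_l=\frac1\pi\int_{-\pi/2}^{\pi/2}Z'(x)\cos2lx\,\mathrm dx$. Taking Fourier coefficients gives, uniformly in $l\ge1$,
$$Z_l-1-(-1)^l=\frac{2Nq^l+q^l-1-(-1)^l(1+2q^l+q^{3l})}{1+q^{2l}}+\mathcal O(N^{-1}).$$

By (5.11), $\sum_jg(\lambda_j)=\frac12\sum_lg_l\,(Z_l-1-(-1)^l)+\mathcal O(N^{-1})$. We substitute this in (5.6) and use (5.7), $m=N/2-1$, and $\log\sinh\eta=\eta-\log2-\sum_lq^{2l}/l$. The result is
$$\log\Phi=\frac N2\log k-\log2-\sum_{l\ge1}a_l+\mathcal O(N^{-1}),$$
where
$$a_l=\frac{q^{2l}}l+\frac{q^l(1-q^{2l})}{2l(1+q^{2l})}\big[1+2q^l+q^{3l}+(-1)^l(1-q^l)\big].$$
Elementary algebra gives
$$a_l=\frac{q^{2l}-q^{4l}}{2l}+\begin{cases}\dfrac{q^l}{l\cosh l\eta},&l\text{ odd},\\[3mm] \dfrac1{l\cosh l\eta}-\dfrac{q^l-q^{2l}}l,&l\text{ even}.\end{cases}$$
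The terms that do not contain $\cosh l\eta$ cancel in the sum over $l$, so $\sum_la_l=\Sigma$. Hence, for both signs,
$$|\epsilon|=\tfrac12e^{-\Sigma}k^{N/2}\big(1+\mathcal O(N^{-1})\big).$$
Since $\varkappa e^{-\Sigma}\ge c$, the lemma follows from (5.10). ∎

### 5.3 Spectral gap in the ferromagnetic case

*Proof of part (a) of the Theorem.* We may assume $t<0$. Put $\rho=\Delta^{-1}$ and measure energies from that of the vector $|{\uparrow\cdots\uparrow}\rangle$. Consider the graph whose vertices are the configurations with $p$ down spins, two of them being adjacent if they differ by an exchange of neighboring spins. In this sector $K_N$ acts as $2hp+2J\mathcal L_p$, where, for real $\psi$,
$$\langle\psi,\mathcal L_p\psi\rangle=\sum_{\text{edges }\{x,y\}}\big(\psi_x^2+\psi_y^2-2\rho\,\psi_x\psi_y\big).$$
Each summand is at least $(1-\rho^2)\max\{\psi_x^2,\psi_y^2\}$.

For $2\le p\le N-2$ the graph is connected and contains a cycle, obtained from two disjoint exchanges. We can then assign to each vertex an incident edge, with no edge used twice. Indeed, orient the cycle and give each of its vertices the outgoing edge. Give every other vertex the first edge of a shortest path to the cycle. It follows that $\mathcal L_p\ge1-\rho^2$.

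For $p=1$ and $p=N-1$ the graph is the path $\{1,\dots,N\}$. Let $e_N$ be the lowest eigenvalue of $\mathcal L_1$, and let $\psi_x=\rho^{x-1}+\rho^{N-x}$. The ratio $(\mathcal L_1\psi)_x/\psi_x$ equals $1-\rho^2$ at interior points and $(1-\rho^2)/(1+\rho^{N-1})$ at the endpoints. Pairing with the positive Perron–Frobenius eigenvector shows that $e_N$ lies between these two numbers.

So the lowest energy in the sectors $1\le p\le N-1$ is $2h+2Je_N$. The sector $p=N$ has energy $2hN$. ∎

### 5.4 Low-lying spectrum in the antiferromagnetic case

*Proof of part (b) of the Theorem.* Let $\mathcal G=\ker\mathcal N$. By Proposition 4.3, it is two-dimensional, invariant under $K_N$, and independent of $h$.

By Lemma 4.1, (4.2), (2.4) and (5.9), there is a constant $C_1$ such that every joint eigenvector has energy at least
$$\mathcal E_N+n\mu'-hM-CtN^{-2},\qquad\mu'=\mu-C_1tN^{-2}.\tag{5.12}$$
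For $n=0$ the energy is $\mathcal E_N-hM+\mathcal O(tN^{-2})$. Assume $0\le h\le\mu'$. By Proposition 4.3,
$$n\mu'-hM\ge n(\mu'-h)-h,\tag{5.13}$$
and the right side is nondecreasing in $n$.

*Even number of sites.* Here $E=\mathcal E_N+\mathcal O(tN^{-2})$, and $E'-E$ is given by Lemma 5.3. For $n\ge1$, (5.13) is at least $\mu'-2h$. Lemma 5.2 with $b=0$ gives an eigenvector with $(n,M)=(1,2)$, which attains this bound up to $\mathcal O(tN^{-2})$. Hence $E''-E=\mu-2h+\mathcal O(tN^{-2})$.

*Odd number of sites.* The space $\mathcal G$ is spanned by two vectors with $M=\pm1$, which are exchanged by the spin flip. They have the same eigenvalue of $H$. Thus $E'-E=2h$ and $E=\mathcal E_N-h+\mathcal O(tN^{-2})$.

If $n=1$, then $M\le1$ because $M$ is odd, so $n\mu'-hM\ge\mu'-h$. If $n\ge2$, then (5.13) is at least $2\mu'-3h$. Lemma 5.2 gives eigenvectors with $(n,M)=(1,1)$ for $b=1$ and $(n,M)=(2,3)$ for $b=0$. They attain these two bounds up to $\mathcal O(tN^{-2})$. Hence $E''-E=\min\{\mu,\,2\mu-2h\}+\mathcal O(tN^{-2})$. ∎
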